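\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Note}[Proposition]{Note}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\dd{\mathfrak{d}}
\def\Sing{\mathrm{Sing}\,\mathcal{F}}
\title[Natural boundaries and second order ODEs]{Absence of natural boundaries for solutions of algebraic ODEs: second order equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that no solution of a second order algebraic ODE with analytic coefficients has a natural boundary inside the domain of the coefficients. A single-valued solution is meromorphic off a countable set, and its movable singularities are isolated. Both statements fail at order three. At order two they were known for autonomous equations, by a theorem of Guillot. The proof uses a finite atlas of asymptotic constants of motion, built from the local period of the solution. As an application, an integer power series that converges in the unit disk and satisfies a second order algebraic ODE with polynomial coefficients is rational.
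\end{abstract}
\maketitle

\section{Introduction}

The singularities that a solution of an algebraic ODE can develop depend strongly on the order of the equation. At order one, Painlev\'e showed that movable singularities are algebraic \cite{Lecons}. At order three they can fill curves and perfect sets. The general solution of the Chazy equation $y'''=2yy''-3y'^2$ is single-valued and has a movable circle as natural boundary \cite{Chazy}, and Fuchsian and Kleinian functions give many more examples; see \cite[\S1.5]{Conte}.

These classical results leave open the case of order two,
\begin{equation}\label{ode}
F(x,y,y',y'')=0,
\end{equation}
where $F\neq0$ is a polynomial in $y,y',y''$ with coefficients analytic in a domain $\cD\subset\CC$. Here movable essential singularities occur, and so do movable accumulation points of branch points \cite{Smith}. Movable singularities are understood for the Painlev\'e equations \cite{GLS}. Those reached along rectifiable paths are also understood for several special families \cite{Smith,Shimomura,FH,KF}. For \emph{autonomous} equations, Guillot \cite{Guillot}, extending his work with Rebelo \cite{GR}, proved that a single-valued maximal solution is defined off a countable set. For the general equation \eqref{ode} it was, as far as we know, undecided whether a solution can have a natural boundary, or be single-valued with a Cantor set of singularities.

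We show that neither can happen. We make no assumption on the form of $F$ or on its other solutions.

The method comes from the work of Costin, Huang and Fauvet \cite{CHF} on first order equations near an irregular singular point. Where a solution is nearly periodic, they interchange the dependent and independent variables and follow loops in the former. They then control the solution over arbitrarily many periods by finitely many asymptotic constants of motion that match on overlaps. Their small parameter is $1/x$. We apply this idea at a hypothetical nonisolated singularity $x_0$ in the finite plane, where the small parameter is the local period $P$ of the solution. It turns out that either $P'=O(P)$, or
\begin{equation}\label{period}
P'\sim\beta(x)P^s,\qquad 0<s<1 .
\end{equation}
In the first case $P$ cannot tend to zero, and no singularity forms. In the second,
\begin{equation}\label{com}
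I=x-\frac{P^{1-s}}{(1-s)\beta(x)}
\end{equation}
is an asymptotic constant of motion. Its value is the position of the singularity, and it allows us to continue the solution along every small circle about that point.

\subsection{Autonomous versus nonautonomous equations}

An autonomous second order equation is a vector field on a compact surface. The countability theorem of \cite{Guillot} follows from a birational classification of the fields that have a single-valued solution. Equation \eqref{ode} is a vector field in dimension three, like the Chazy equation. It is not algebraic in $x$, and the solution is only given near a piece of its boundary. Our argument is therefore local in $x$.

Several ingredients are borrowed. The limiting affine structures on invariant curves, their classification, and their relation to holonomy and to eigenvalues are due to Guillot and Rebelo for surfaces \cite{GR,Guillot}. Lemmas \ref{types} and \ref{expo} are the versions with a drifting parameter $x$, and the rescaling in them is a form of Painlev\'e's $\alpha$-method. Bounding a logarithmic derivative along paths that avoid small disks is familiar from proofs of the Painlev\'e property \cite{GLS}. The two cases above are akin to the tangential and nontangential maps of \cite{ABT}. The main new step is the construction and matching of the constants \eqref{com}, in \S\S\ref{Speriod}--\ref{Smatch}.

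\subsection{Normalization and definitions}

\begin{Definition}
Let $\Omega,U\subset\cD$ be domains that intersect. A meromorphic function $y$ on $\Omega$ is {\bf maximal in $U$} if the following holds: whenever a meromorphic function on a disk $B\subset U$ agrees with $y$ near some point of $B\cap\Omega$, we have $B\subset\Omega$.
\end{Definition}

Thus a single-valued function on its full domain of existence is maximal. So is a function given on one side of a natural boundary, if $U$ is a small disk centered on that boundary.

We regard \eqref{ode} as a meromorphic vector field $\delta$ on a complex threefold $X$, where $x:X\to\Delta$ is a proper submersion onto a disk and $\delta x=1$. Locally
\[
\delta=W/f,\qquad f=Wx,
\]
with $W$ holomorphic and vanishing only in codimension at least two. The fields $W$ define a foliation $\cF$ by curves, and the functions $f$ define a divisor $Z\supset\Sing$. Leaves are taken in $X\setminus\Sing$. A leaf is \emph{vertical} if $x$ is constant on it, that is, if it lies in $Z$. Let $D_1,D_2,\dots$ be the invariant components of $Z$, and let $D_i^\circ$ be $D_i$ with $\Sing$ and all other components of $Z$ removed.

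\begin{Proposition}\label{model}
Apart from a countable set, $\cD$ is covered by countably many disks $\Delta$, each carrying finitely many pairs $(X,\delta)$ with holomorphic maps $Y:X\to\PP^1$, such that:
\begin{enumerate}
\item[(a)] A meromorphic solution of \eqref{ode} on a domain $\Omega\subset\Delta$ either extends to $\Delta$, or equals $Y\circ\varphi$ for a holomorphic section $\varphi:\Omega\to X$, tangent to $\cF$, of one of these $X$.
\item[(b)] $\Sing$ is a finite disjoint union of sections. At each of its points the linear part of $W$ has a nonzero eigenvalue, and there are coordinates $(u,v,x)$ with $\Sing=\{u=v=0\}$ and $Z\subset\{uv=0\}$.
\item[(c)] Each $D_i$ is smooth, and $x|_{D_i}$ is a submersion with connected fibers. The set $D_i\setminus D_i^\circ$ is a finite disjoint union of sections. Some section of $D_i^\circ$ lies in a surface $\Sigma_i$ transversal to $\cF$. Every vertical leaf lies in some $D_i$.
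\end{enumerate}
\end{Proposition}

This follows from known resolution theorems; see \S\ref{Smodel}.

\subsection{The hodograph transformation}

Let $D=D_i$ have multiplicity $p$ in $Z$, and let $\Sigma$ be a surface transversal to $\cF$ at a point of $D^\circ$ over $x_0$. An equation $v$ of $D$ and the function $c=x$ are coordinates on $\Sigma$. Extend them to local first integrals, and choose $t$ with $W=\partial_t$ and $\Sigma=\{t=0\}$. Since $\partial_tx=f$ is $v^p$ times a unit, a quadrature gives
\begin{equation}\label{hodo}
x=c+v^pz(t,v,c),\qquad \partial_tz\ne0,\quad z(0,v,c)=0 .
\end{equation}
Put $C=D\cap\{x=x_0\}$ and $C^\circ=C\cap D^\circ$. If $v$ and $c$ are continued along paths in $C^\circ$, then $z(t):=z(t,0,x_0)$ becomes a multivalued, locally injective function on $C^\circ$. The holonomy of a loop $\gamma$ has the form
\begin{equation}\label{hol}
h_\gamma(v,c)=\big(\mu_\gamma(c)v+O(v^2),\ c+\omega_\gamma(c)v^p+O(v^{p+1})\big).
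\end{equation}
Along $\gamma$ the function $z$ turns into $\omega_\gamma(x_0)+\mu_\gamma(x_0)^pz$. We call this affine map the \emph{monodromy} of $\gamma$. A change of transversal replaces $(v,c)$ by $(v\cdot\text{unit},\,c+O(v^p))$.

On $\Sigma_i$, the coefficients of the expansion of $h_\gamma-\mathrm{id}$ in powers of $v$ are analytic in $\Delta$. As $i$ and $\gamma\in\pi_1(D_i^\circ)=\pi_1(C^\circ)$ vary, we get countably many functions.

\begin{Definition}
A point $x_0\in\Delta$ is {\bf generic} if each of these functions that vanishes at $x_0$ vanishes identically.
\end{Definition}

All but countably many points are generic.

\section{Main results}

\subsection{Singularities of single-valued solutions}

\begin{Theorem}\label{T1}
There is a countable set $S\subset\cD$, depending only on $F$, with the following property. If a meromorphic solution $y$ of \eqref{ode} on $\Omega$ is maximal in $U$, then $U\setminus\Omega$ is countable, and its nonisolated points belong to $S$.
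\end{Theorem}

The theorem follows from a local statement, proved in \S\ref{Sproofs}.

\begin{Proposition}\label{local}
Let $X\to\Delta$ be as in Proposition \ref{model}, possibly restricted to a smaller disk. Let $y=Y\circ\varphi$, defined on $\Omega\subset\Delta$, be maximal in $\Delta$. Then every generic $x_0\in\Delta\cap\partial\Omega$ has a punctured neighborhood contained in $\Omega$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $S$ consist of the points not covered in Proposition \ref{model} and the nongeneric points of all the pairs $(X,\delta)$. Let $x_0\in U\cap\partial\Omega$, $x_0\notin S$. Take a small disk $\Delta\subset U$ about $x_0$ and a component $\Omega'$ of $\Omega\cap\Delta$. Then $y|_{\Omega'}$ is maximal in $\Delta$ and does not extend to $\Delta$. By Proposition \ref{local}, $\Delta\cap\partial\Omega'$ is countable. A countable set does not disconnect $\Delta$, so $\Omega'=\Delta\setminus\partial\Omega'$. Hence $x_0\in\partial\Omega'$, and $x_0$ is isolated in $U\setminus\Omega$. It follows that $U\cap\partial\Omega$ is countable, and by the same connectedness argument it equals $U\setminus\Omega$.
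\end{proof}

\subsection{Natural boundaries}

In the next statement the complete analytic function defined by $y$ may be multivalued.

\begin{Theorem}\label{T2}
Let $y$ be a meromorphic solution of \eqref{ode} in a Jordan domain $\Omega\subset\cD$. Then $y$ continues analytically through every point of a dense open subset of $\cD\cap\partial\Omega$.
\end{Theorem}

\begin{proof}
Let $U\subset\cD$ be a disk centered on $\partial\Omega$. Since $U\setminus\Omega$ is uncountable, $y$ is not maximal in $U$. So there is a disk $B\subset U$, $B\not\subset\Omega$, with a meromorphic function $\tilde y$ equal to $y$ on a component $V$ of $B\cap\Omega$. Take $b\in B\cap\partial V\subset\partial\Omega$. As $\Omega$ is a Jordan domain, $b$ has a neighborhood $B'\subset B$ with $B'\cap\Omega$ connected, and hence contained in $V$. Thus $\tilde y$ continues $y$ through $B'\cap\partial\Omega$, analytically away from its poles.
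\end{proof}

\begin{Corollary}\label{C1}
Let $y=\sum a_nx^n$ have radius of convergence $1$ and satisfy \eqref{ode}, with coefficients analytic on the closed unit disk (for instance, polynomial).
\begin{enumerate}
\item[(i)] If the $a_n$ are integers, or take finitely many values, then $y$ is rational.
\item[(ii)] The set $\{n:a_n\ne0\}$ has positive upper density.
\end{enumerate}
\end{Corollary}

\begin{proof}
By the theorems of P\'olya--Carlson and Szeg\H{o}, a series as in (i) is rational or has the unit circle as natural boundary. By Fabry's theorem, the circle is a natural boundary if the set in (ii) has density zero. See \cite[Ch.~11]{Remmert}. Now apply Theorem \ref{T2}.
\end{proof}

\section{Proofs and further results}\label{Sproofs}

\subsection{Proof of Proposition \ref{model}}\label{Smodel}

We use resolution of singularities of analytic spaces \cite{BM}, and the following part of \cite[Theorem A]{RR} (see also \cite{MP}).

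\smallskip
\emph{For a foliation by curves near $0\in\CC^3$ there is a finite sequence of blow-ups, with smooth centers in the successive singular sets, after which all but finitely many singular points are elementary, that is, have a nonzero eigenvalue.}
\smallskip

By \emph{shrinking} we mean removing a discrete set of values of $x$ and passing to small disks about the remaining points. Countably many disks suffice, so finitely many shrinkings lose only a countable set.

Given a solution $y$, take a nonzero partial derivative of $F$ in $(y,y',y'')$, of maximal order among those that vanish identically on $y$. Its derivative in the highest variable it contains does not vanish identically on $y$. Differentiating totally in $x$ if needed, we obtain one of finitely many second order equations, again written $F=0$, with $F_{y''}\not\equiv0$ along $y$. Take the component of the closure of $\{F=0\}$ in $\cD\times(\PP^1)^3$ that contains the curve $(x,y,y',y'')$, and resolve it. This gives $X$, $Y$ and $\delta$, and after shrinking $x$ is a submersion. The curve meets the smooth locus, so it lifts to a section $\varphi$.

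After shrinking, $\Sing$ is a disjoint union of sections. Apply the quoted theorem at its points in one fiber, and shrink again. Then all singular points are elementary. The centers of the blow-ups that survive shrinking are sections. If $\varphi$ lies in one of them, then $y$ extends to $\Delta$; otherwise $\varphi$ lifts.

Blowing up a singular section $\{u=v=0\}$ keeps the singular points elementary. Indeed, the eigenvalues of $W$ are $0$ and the eigenvalues $\lambda_1,\lambda_2$ of the linear part of $(Wu,Wv)$ in $(u,v)$. If this linear part is not scalar, the new singular points are its eigendirections, with eigenvalues $0,\lambda_1,\lambda_2-\lambda_1$ or $0,\lambda_2,\lambda_1-\lambda_2$. If it is scalar for all $x$, there are no new singular points.

Now blow up the singular sections along which the total transform of $Z$ does not have simple normal crossings, shrinking each time. On a general fiber this is part of the embedded resolution of a curve, so it terminates. This gives (b).

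Away from $\Sing$, the singular locus of $\bigcup D_i$ is a union of vertical leaves, which shrinking removes. Shrinking also removes the components of $Z$ that lie in fibers, and the vertical leaves in noninvariant components. The rest of (c) holds after a further shrinking, by generic smoothness and Stein factorization. \qed

\subsection{The cluster set}

From now on we are in the setting of Proposition \ref{local}, with $x_0$ fixed. Put
\[
L=\varphi(\Omega),\qquad K=\overline L\setminus L,\qquad K_b=K\cap\{x=b\}.
\]
Then $K$ is the part of $\overline L$ over $\partial\Omega$. Maximality and Riemann's extension theorem give:
\begin{enumerate}
\item[(R)] If $\varphi$ maps a punctured neighborhood of $b\in\Delta$ into a relatively compact coordinate box, then $b\in\Omega$.
\end{enumerate}

\begin{Lemma}\label{cluster}
A leaf that meets $L$ lies in $L$. Each $K_b$ is a union of fibers of some of the $D_i$ and of points of $\Sing$. The set $K_{x_0}$ contains at least one such fiber.
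\end{Lemma}

\begin{proof}
Suppose a point of $K_b$ lies on a nonvertical leaf. In a flow box about it, the nearby plaques are finite branched covers of a fixed disk $B\ni b$. One of them contains a point $\varphi(a)$, $a\in B$. Inverting $x$ on this plaque continues $\varphi$ along all paths in $B$ that avoid a finite set. By maximality these paths stay in $\Omega$, and (R) gives $b\in\Omega$, which is false.

Thus $L$ is open and closed in every leaf that it meets. This proves the first claim and shows that $\overline L$ is invariant. A leaf that meets $K$ is then vertical and contained in $K$, and Proposition \ref{model}(c) gives the second claim.

Suppose $K_{x_0}$ is finite. For a small disk $B\ni x_0$, $\varphi$ maps a component $V$ of $B\cap\Omega$ into a single coordinate box. The function $f\circ\varphi\not\equiv0$ tends to $0$ on $B\cap\partial V$, since $K\subset Z$. By Rad\'o's theorem its extension by zero is analytic in $B$. So $B\setminus V$ is discrete, and (R) gives $x_0\in\Omega$, a contradiction.
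\end{proof}

\subsection{Behavior to leading order}

Let $C\subset K_{x_0}$ be a fiber of some $D_i$, and let $\Sigma$ be a transversal at a point of $C^\circ$. By Lemma \ref{cluster} there are points $\varphi(a_n)\in\Sigma$ tending to that point. For any such sequence put
\begin{equation}\label{rescale}
\varepsilon_n=v(\varphi(a_n))^p\neq0,\qquad \Omega_n=\frac{\Omega-a_n}{\varepsilon_n},\qquad \varphi_n(\zeta)=\varphi(a_n+\varepsilon_n\zeta).
\end{equation}
Let $O\subset\CC$ be the set of all values of $z$, and let $G$ be its monodromy group.

\begin{Lemma}\label{types}
{\rm(i)} Each compact subset of $O$ lies in $\Omega_n$ for large $n$. On $O$, $\varphi_n$ converges locally uniformly to a map $\Phi:O\to C^\circ$ that inverts every branch of $z$.

{\rm(ii)} A loop with trivial monodromy has trivial holonomy.

{\rm(iii)} Either $G$ is a discrete group of Euclidean isometries, and we put $\hat O=\CC$; or $G$ is a discrete group that fixes a point $z_*$ and contains a contraction, and we put $\hat O=\CC\setminus\{z_*\}$. In both cases $H=\hat O\setminus O$ is a finite union of orbits, and $\Phi$ identifies $C$ with the compactification of $\hat O/G$.
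\end{Lemma}

\begin{proof}
(i) Continue the plaque of $\varphi(a_n)$ along a path in $C^\circ$. It stays in $L$, and by \eqref{hodo} the function $(x-a_n)/\varepsilon_n$ on it converges to the corresponding branch of $z$. So $\varphi_n$ converges locally to the inverse of that branch. Since $\varphi_n$ is single-valued, these inverses agree.

(ii) It is enough to treat $\Sigma=\Sigma_i$. If $\gamma$ has trivial monodromy, then $h_\gamma(\varphi(a_n))$ is a point of $L\cap\Sigma$ over $a_n+o(\varepsilon_n)$. Since $L$ is a graph, this point lies in the plaque of $\varphi(a_n)$, and so equals $\varphi(a_n)$. By genericity, a nonzero component of $h_\gamma-\mathrm{id}$ is a power of $v$ times a unit near $(0,x_0)$. It cannot vanish at these points, so $h_\gamma=\mathrm{id}$.

(iii) The map $\Phi$ is locally injective and its fibers are the orbits of $G$. So $G$ acts freely on $O$ with discrete orbits, and $C^\circ=O/G$. If $G$ contains a contraction, it contains no nontrivial translation, since conjugation would give arbitrarily small ones. Then $G$ is abelian and fixes the center $z_*$ of the contraction. In either case $\hat O/G$ is a torus, $\CC$ or $\CC^*$. The injection $C^\circ\to\hat O/G$ extends to an isomorphism of the compactifications.
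\end{proof}

In the Euclidean case we call $C$ \emph{finite}, \emph{cylindrical} or \emph{elliptic} according as the translations in $G$ have rank $0$, $1$ or $2$. In the other case $C$ is a \emph{Hopf} curve. The points of $C\setminus C^\circ$ that come from $H$ are \emph{punctures}, and the others are \emph{ends}. In a coordinate $u$ centered at any of these points, $dz/du$ is $u^{\kappa-1}$ times a unit, where
\begin{equation}\label{kappa}
\kappa=\begin{cases}
1/m&\text{at a puncture whose stabilizer in $G$ has order $m$},\\
-1/|G|&\text{at the unique end of a finite curve},\\
0&\text{at an end of a cylindrical curve}.
\end{cases}
\end{equation}
In the last case, the monodromy of a small loop generates the translations in $G$. Elliptic and Hopf curves have no ends.

\subsection{Passing through singular points}

\begin{Lemma}\label{expo}
Let $q\in C\setminus C^\circ$. Then $q\in\Sing$, and the eigenvalue of $W$ along $C$ is nonzero. Normalize it to $1$, and write $D_i=\{v=0\}$, $f=u^lv^p\cdot\text{\rm unit}$, and $\lambda=(Wv/v)(q)$. Then
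\begin{equation}\label{kl}
\kappa=p\lambda+l,
\end{equation}
and the eigenvalue ratio $\lambda$ is constant along the singular section.

If $\lambda<0$, then $\{u=0\}$ is an invariant component of $Z$, of multiplicity $p'=l>0$. Its fiber $C'$ lies in $K_{x_0}$, and the exponent of $C'$ at $q$ is $\kappa'=\kappa/\lambda$.
\end{Lemma}

\begin{proof}
Let $A_1,A_2,A_3$ be the restrictions of $Wu$, $Wv/v$ and $f/v^p$ to $C$. Linearizing the equations of the leaves along $C$ gives
\[
\frac{dz}{du}=\mathrm{const}\cdot\frac{A_3}{A_1}\exp\Big(p\int\frac{A_2}{A_1}\,du\Big).
\]
By \eqref{kappa}, $A_2/A_1$ has at most a simple pole. If $q\notin\Sing$, then $A_1(q)\ne0$ and $A_3(q)=0$, so $\kappa\ge2$, which is impossible. The eigenvalues at $q$ are $A_1'(q)$, $A_2(q)$ and $0$. If $A_1'(q)=0$, then $A_2(q)\ne0$ and the pole is multiple. Hence $A_1'(q)\neq0$, and \eqref{kl} follows.

In particular $\lambda$ is rational at $x_0$. For a small loop about $q$ we have $\mu_\gamma(x)=e^{2\pi i\lambda(x)}$. Genericity, applied to a power of $\gamma$, shows that $\lambda(x)$ is constant.

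Let $\lambda<0$. After a temporary linear change of $u$ we have, near $q$,
\[
Wu=u+o(|u|+|v|),\qquad Wv=(\lambda+o(1))v,\qquad Wx=O(v).
\]
Work in the box $|u|,|v|\le\epsilon$, $|x-x_0|\le\epsilon^{1/2}$, with $\epsilon$ small. Take points of $L$ tending to a point of $C$ with $|u|=\epsilon/2$, and follow the real flow of $-W$. The orbits leave the box through $|v|=\epsilon$ after times tending to infinity, and along them $x$ differs from its initial value by $O(v)$.

Let $\xi\in\overline L$ be a limit of the exit points. Its forward $W$-orbit stays in the box and satisfies $x-x_0=O(v)$. It also satisfies $|u|\le|v|$, for otherwise $u$ would grow exponentially. So it tends to $q$ exponentially, and $\xi$ lies on the strong stable manifold of $q$. This is a smooth holomorphic curve transversal to $D_i$.

By Lemma \ref{cluster} this curve, with $q$ removed, lies in $L$ or in $K$. In the first case $x$ is injective on it, and (R) gives $x_0\in\Omega$. So it lies in $K_{x_0}$, in the fiber of a second invariant component. Finally, \eqref{kl} for $C'$ reads $\kappa'=l/\lambda+p=\kappa/\lambda$.
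\end{proof}

Suppose $\lambda<0$ at a puncture of $C$. Then $\kappa'<0$, so $C'$ is finite, with group $G'$, and $q$ is its end. We get $\lambda=-|G'|/m$, and \eqref{kl} becomes $p'm-p|G'|=1$. If $C$ is also finite, then $m\le|G|$, and so
\begin{equation}\label{mono}
\frac{p'}{|G'|}>\frac{p}{|G|}.
\end{equation}

\begin{Lemma}\label{core}
Not all curves in $K_{x_0}$ are finite.
\end{Lemma}

\begin{proof}
Otherwise take $C'$ with $p'/|G'|$ minimal. At its end the exponent is negative, hence so is the eigenvalue ratio, by \eqref{kl}. Lemma \ref{expo} gives a curve $C\subset K_{x_0}$ with positive exponent at that point. This contradicts \eqref{mono}.
\end{proof}

The next lemma shows that no singularities of $y$ are hidden near the points of $H$.

\begin{Lemma}\label{fill}
For every $C\subset K_{x_0}$ and every rescaling \eqref{rescale}, each compact subset of $\hat O$ lies in $\Omega_n$ for large $n$.
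\end{Lemma}

\begin{proof}
Let $\zeta_0\in H$ correspond to the puncture $q$. Choose $u$ so that $W=u\partial_u$ on $C$. The circle $|u|=\epsilon$ in $C$ lifts to a Jordan curve $J\subset O$ about $\zeta_0$ that covers it $m$ times. Put $\Gamma_n=\varphi_n(J)\subset L$. It suffices to show that $x(\Gamma_n)$ is contractible in $\Omega$ for large $n$.

\emph{Case $\lambda\ge0$.} Take $\xi_n\in\Gamma_n$. The $W$-time along $\Gamma_n$ is $\tau_n\to2\pi im$. Hence
\[
\psi(\nu)=\exp\Big(\frac{\tau_n\log\nu}{2\pi i}\,W\Big)\xi_n
\]
is single-valued near $|\nu|=1$. Continue it to annuli $r\le|\nu|\le1$ as long as it stays in a small box about $q$ in which $|u|\le2\epsilon$.

The function $v\circ\psi$ has no zeros and has winding number $m\lambda\ge0$. So the mean of $\log|v|$ on $|\nu|=r$ does not increase as $r$ decreases. Since $W\log v$ is bounded, $v\circ\psi=O(v(\xi_n))$ uniformly. The mean of $x$ on these circles is constant and $Wx=O(v)$, so $x\circ\psi=x_0+o(1)$. Finally $Wu=u+o(1)$, so $|u|$ cannot reach $2\epsilon$ as $r$ decreases.

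Thus, for large $n$, $\psi$ maps the whole punctured disk into $L$ and into the box, and it extends to $\nu=0$. As $x\circ\psi$ is open, (R) gives $x(\psi(0))\in\Omega$. So $x(\Gamma_n)$ is contractible.

\emph{Case $\lambda<0$.} Assume that the lemma holds for the finite curve $C'$. Move each point of $\Gamma_n$ by the real flow of $-W$ until $|v|=\epsilon$. This is a homotopy in $L$. Since $Wx=O(uv)$, the resulting curves $\Gamma_n'$ approach the circle $\Lambda=\{|v|=\epsilon\}$ of $C'$.

Passing to a subsequence, rescale along $C'$ at plaques that meet $\Gamma_n'$. Since $G'$ is finite, a large circle $|\zeta|=R$ surrounds $H'$ and the preimage of $\Lambda$. By Lemma \ref{types}(i), the rescaled curve $x(\Gamma_n')$ cannot meet this circle for large $n$. It therefore lies in the disk $|\zeta|<R$, which lies in the rescaled domain by assumption. So $x(\Gamma_n)$ is contractible.

By \eqref{mono}, descending induction on $p/|G|$ proves the lemma for all finite curves. The two cases then prove it for the other curves.
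\end{proof}

\begin{Lemma}\label{hopf}
If $K_{x_0}$ contains a Hopf curve, then $\Omega$ contains a punctured neighborhood of $x_0$.
\end{Lemma}

\begin{proof}
Take a holonomy $h$ as in \eqref{hol} with $|\mu|<1$, where $\mu$ and $\omega$ are evaluated at $x_0$. It contracts $v$ and changes $x$ by $O(v^p)$. To points of $L\cap\Sigma$ tending to $(0,x_0)$, apply $h^{-1}$ until $|v|$ first exceeds a fixed small number. A limit $\xi$ of the resulting points has $v\ne0$, and $h^n(\xi)\to(0,x_0)$. Since $\xi\notin Z$, we have $\xi\in L$.

Use $\varphi(a_n)=h^n(\xi)$ in \eqref{rescale}. Then $\varepsilon_{n+1}/\varepsilon_n\to\mu^p$ and $(a_{n+1}-a_n)/\varepsilon_n\to\omega$. Hence $(x_0-a_n)/\varepsilon_n\to\omega/(1-\mu^p)=z_*$. By Lemma \ref{fill}, the annuli $|\mu|^{2p}|\varepsilon_n|\le|x-x_0|\le|\varepsilon_n|$ lie in $\Omega$ for large $n$, and consecutive ones overlap.
\end{proof}

\subsection{The local period and the constants of motion}\label{Speriod}

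By Lemmas \ref{core} and \ref{hopf}, we may assume that $K_{x_0}$ contains an elliptic or cylindrical curve. At a cylindrical end, \eqref{kl} gives $\lambda=-l/p$. If $l>0$ we call the end a \emph{corner}; by Lemma \ref{expo} it is also an end of a second cylindrical curve in $K_{x_0}$. If $l=0$ we call it a \emph{saddle-node}.

Let $\cC$ be either one elliptic curve in $K_{x_0}$, or the union of all curves reached from one cylindrical curve by crossing corners. Let $\cC^*$ be $\cC$ minus its punctures. Thus the ends belong to $\cC^*$.

On a cylindrical curve of multiplicity $p$, we distinguish the $p$-th powers of the two generators of the translation group. On an elliptic curve, we distinguish the conjugates in $G$ of the $p$-th power of one nontrivial translation. In both cases these are finitely many translations, all of the same length. By Lemma \ref{types}(ii) they determine finitely many \emph{distinguished holonomies} at each point of $C^\circ$. Transport along a path takes distinguished holonomies to distinguished holonomies. A translation has $\mu(x_0)^p=1$, so a distinguished holonomy has $\mu(x_0)=1$, and then $\mu\equiv1$ by genericity.

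We now attach \emph{charts} to the points of $\cC^*$. Each chart carries a germ of a map $T$ that commutes with $W$ and induces a distinguished holonomy. Its \emph{local period} is
\[
P=x\circ T-x,\qquad\text{so that}\qquad \delta P=\frac{f\circ T}{f}-1 .
\]
For holomorphic germs, $O(\cdot)$ will denote divisibility.

\subsubsection*{Regular charts}
At a point of $C^\circ$, write a distinguished holonomy as
\[
h(v,c)=(ve^{\eta},\,c+v^p\omega(v,c)),\qquad \eta=O(v),\quad\omega(0,x_0)\ne0.
\]
If $\eta=O(v^p)$, put $s=1$. Otherwise $\eta=v^k(a(c)+O(v))$ with $0<k<p$, and we put $s=k/p$. A change of transversal changes $\eta$ by $O(v\eta)+O(v^p)$. Hence $s$ depends only on $C$, and $a(x_0)\ne0$ by genericity.

Let $T(t,v,c)=(t,h(v,c))$. From \eqref{hodo} and $f=v^p\partial_tz$ we get $P=v^p(\omega(0,x)+O(v))$ and
\begin{equation}\label{dP}
\delta P=p\eta+O(v\eta)+O(f).
\end{equation}
This gives the precise form of \eqref{period}:
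\begin{equation}\label{eqP}
\delta P=O(P)\quad(s=1),\qquad\quad \delta P=\beta(x)P^s(1+O(v))\quad(s<1).
\end{equation}
Here $P^s$ is a holomorphic branch and $\beta(x_0)\ne0$. Define
\begin{equation}\label{defg}
g=\log|P|\quad(s=1),\qquad\quad g=\frac{P}{(1-s)\beta(x)P^s}\quad(s<1).
\end{equation}
For $s<1$ the function $g$ does not depend on the branch, and $\delta g=1+O(v)$.

\begin{Lemma}\label{change}
Let $\tilde T$ be a germ that is the identity on $\{v=0\}$ and acts on plaques by the same $h$. Suppose that $\tilde t\circ\tilde T-\tilde t=O(f)$ for some $\tilde t$ with $W\tilde t\ne0$. Then $\tilde P=x\circ\tilde T-x$ satisfies \eqref{eqP} with the same $s$ and $\beta$. Moreover $\tilde g-g=O(f)$ if $s=1$, and $\tilde g-g=O(vf)$ if $s<1$.
\end{Lemma}

\begin{proof}
The map $h$ changes $v$ by $O(v\eta)$ and $c$ by $O(f)$. So $t\circ\tilde T-t=O(v\eta)+O(f)$, and $\tilde P-P=O(v\eta f)+O(f^2)$. This settles the case $s=1$. If $s<1$, then $\tilde P-P=O(v^{p+k+1})$ and $\delta\tilde P-\delta P=O(v^{k+1})$. Since $g=O(v^{p-k})$, we get $\tilde g-g=O(v^{p+1})$.
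\end{proof}

\subsubsection*{Charts at the ends}
Put $w=u^lv^p$. Let $\dd=uv$ at a corner and $\dd=v$ at a saddle-node. We first arrange that
\begin{equation}\label{nf}
Wu=\begin{cases}u&\text{at a corner},\\ u+O(f)&\text{at a saddle-node},\end{cases}
\qquad W\log v=\lambda+\alpha,\quad\alpha=O(\dd).
\end{equation}
At a corner, the first relation is obtained by dividing $W$ by a unit. At a saddle-node, suppose that $Wu=uA+r(x)v^j+O(v^{j+1})$, with $A$ a unit and $j\ge1$. The function $Wv/v$ vanishes on $\{u=v=0\}$. Hence replacing $u$ by $u+r(x)v^j/A(0,0,x)$ raises $j$. We repeat this until $j\geq p$, and then divide $W$ by $A$.

Now $\alpha(0,0,x)=0$, because $\lambda$ is constant. Multiply $v$ by
\[
\exp\Big(-\int_0^u\alpha(u,0,x)\frac{du}u\Big)
\quad\text{and, at a corner, by}\quad
\exp\Big(-\int_0^v\frac{\alpha(0,v,x)}{\lambda+\alpha(0,v,x)}\frac{dv}v\Big).
\]
This gives $\alpha=O(\dd)$.

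Let $T=\exp(\pm2\pi ipW)$, with one chart for each sign. Since $p\lambda=-l$, the map $T$ is the identity on $\{\dd=0\}$. Its trajectories turn $p$ times about $q$ on $C$ and, at a corner, $p'=l$ times on $C'$. So $T$ induces distinguished holonomies. Put $\eta=\log(v\circ T/v)=O(\dd)$. Integrating $f$ along the flow gives $P=w\,(e_0(x)+O(\dd))$ with $e_0(x_0)\ne0$. Formula \eqref{dP} holds as before.

\begin{Lemma}\label{reson}
Either $\eta=O(f)$, or $\eta=w^s(a(x)+O(\dd))$, where $0<s<1$, $w^s$ is a monomial in $u,v$, and $a\not\equiv0$.
\end{Lemma}

\begin{proof}
Since $T$ commutes with $W$, we have $W\eta=\alpha\circ T-\alpha=O(\dd\eta)+O(f)$. By \eqref{nf},
\begin{equation}\label{homol}
(u\partial_u+\lambda v\partial_v)\eta=-\alpha\,v\partial_v\eta+O(\dd\eta)+O(f).
\end{equation}
Expand $\eta$ in monomials $u^iv^j$, with coefficients depending on $x$, and consider those not divisible by $w$. Call one of them minimal if it is not divisible by $\dd$ times another one. A minimal monomial does not occur on the right side of \eqref{homol}. Hence $i+\lambda j=0$, and the monomial is $w^s$ with $0<s<1$.

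Of two distinct monomials that are powers of $w$, the higher is divisible by $\dd$ times the lower. So there is at most one minimal monomial. If there is none, then $\eta=O(f)$. If it is $w^s$, then $\dd w^s$ divides $w$ and all the other monomials of $\eta$.
\end{proof}

Thus \eqref{eqP} holds in the end chart. Lemma \ref{change} applies at the nearby points of $C^\circ$, with $\tilde t=u$. It shows that $s$ is the number already attached to $C$, and that $\beta(x_0)\neq0$. We define $g$ by \eqref{defg}.

At a corner we must also match with $C'$. Let $T_*$ be the time $\pm2\pi ip$ map of $\lambda W/(\lambda+\alpha)$. It preserves $v$. It is obtained from $T$ by flowing along $W$ for an extra time $\theta=\log(u\circ T_*/u)$, where $\eta+\theta(\lambda+O(\dd))=0$. Hence $l\theta=p\eta(1+O(\dd))$, and the period $P_*$ of $T_*$ satisfies $P_*-P=O(f\eta)$. Exchanging the roles of $u$ and $v$ in \eqref{dP} gives
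\[
\delta P_*=l\theta+O(u\theta)+O(f)=p\eta+O(u\eta)+O(f).
\]
So $P_*$ satisfies \eqref{eqP} with the same $s$ and $\beta$, and with $O(u)$ in place of $O(v)$. The corresponding function $g_*$ satisfies $g_*-g=O(f)$. Lemma \ref{change} applies to $T_*$ along $C'$, with $\tilde t=v$. In particular, $s$ is the same for all curves of $\cC$.

When $s<1$, a discrepancy $O(f)$ between $g$ and $g_*$ is too large for our purpose. We spread it over the passage through the corner, by replacing $g$ with
\[
\hat g=\chi g+(1-\chi)g_*,\qquad \chi=\frac{\log|v|}{\log|uv|}\in[0,1].
\]
Along leaves, $d\log u$ and $d\log v$ are $O(|dx|/|f|)$. Therefore
\[
|g-g_*|\,|d\chi|=O\Big(\frac{|dx|}{|\log|uv||}\Big),\qquad
\chi|v|+(1-\chi)|u|=O\Big(\frac1{|\log|uv||}\Big).
\]
It follows that $|d\hat g-dx|=o(|dx|)$ as $f\to0$. Near a point of $C^\circ$ we have $\chi\to1$, so $\hat g-g=o(f)$. Likewise $\hat g-g_*=o(f)$ near a point of $C'^\circ$.

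Dropping the hat, we have proved the following.

\begin{Proposition}\label{atlas}
There is $s\in(0,1]$ such that in each chart $|P|\asymp|f|$, and the following hold off $Z$ as $f\to0$.
\begin{enumerate}
\item[(i)] If $s=1$, then $g=\log|P|$, and $|dg|=O(|dx|)$ along leaves.
\item[(ii)] If $s<1$, then $|g|\asymp|P|^{1-s}$, and $I=x-g$ satisfies $|dI|=o(|dx|)$ along leaves.
\item[(iii)] Suppose two charts induce the same holonomy at a point of $\cC^*$ that is not an end. Near that point their functions $g$ differ by $O(f)$ if $s=1$, and by $o(f)$ if $s<1$.
\end{enumerate}
\end{Proposition}

\subsection{Matching, and the proof of Proposition \ref{local}}\label{Smatch}

For each curve of $\cC$, let $|\omega|$ be the length of its distinguished translations. Take open disks about the points of $H$, with disjoint closures and a common radius less than $|\omega|/20$. Remove their images from $\cC$. This leaves a compact set $\cC_0\subset\cC^*$.

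At each point of $\cC_0$ take one chart for each distinguished holonomy, or the two charts above if the point is an end. Take a small compact neighborhood $Q\subset X$ of the point on which these charts are defined. We require that $Q\cap Z\cap\{x=x_0\}\subset\cC^*$, and that $Q$ contain no end other than possibly its center. Keep finitely many $Q$ whose interiors cover $\cC_0$.

A \emph{station} is a point $a\in\Omega$ together with one of these charts, such that $\varphi(a)\in Q\setminus Z$. We write $\rho,g,I$ for the values of $|P|,g,I$ at $\varphi(a)$. There are stations arbitrarily close to $x_0$, since $\cC\subset K_{x_0}$.

\begin{Lemma}\label{step}
There are a disk $B$ centered at $x_0$ and a constant $M$ with the following properties. For every station $a\in B$, the disk $|x-a|\le10\rho$ lies in $\Omega$. For every $\vartheta$ with $|\vartheta|=1$ there is a station $a'$ such that $|a'-a-\rho\vartheta|\le\rho/10$ and
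\[
|g'-g|\le M\rho\quad(s=1),\qquad\quad |I'-I|\le10^{-3}|a'-a|\quad(s<1).
\]
\end{Lemma}

\begin{proof}
Otherwise the statement fails, with $M=n$, for stations $a_n\to x_0$ and directions $\vartheta_n$. Passing to a subsequence, we may assume that the chart is fixed and that $\varphi(a_n)\to\xi\in Q\cap K_{x_0}\subset\cC^*$.

Suppose $\xi$ is an end. For $\tau$ in any fixed disk, $\exp(\tau W)\varphi(a_n)$ lies in $L$ and tends to $\xi$. Its $x$-coordinate is $a_n+f(\varphi(a_n))\,\tau(1+o(1))$. These values cover the required disk, and the points are stations in the same chart. The estimates follow from Proposition \ref{atlas}(i) and (ii).

Suppose $\xi\in C^\circ$. Rescale as in \eqref{rescale}, at the points where the plaques of $\varphi(a_n)$ meet a transversal through $\xi$. These points lie over $a_n+o(\varepsilon_n)$, and $\rho_n\sim|\omega\varepsilon_n|$. Lemma \ref{fill} gives the claim about the disk.

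We may assume that $\rho_n\vartheta_n/\varepsilon_n$ converges. Within $|\omega|/20$ of the limit there is $\zeta'\in O$ with $\Phi(\zeta')\in\cC_0$. Let $a_n'$ be the point corresponding to $\zeta'$. Join $0$ to $\zeta'$ by a smooth path in $O$. Transport the holonomy of our chart along the image of this path in $C^\circ$, and cover the image by finitely many regular charts that induce the transported holonomy. At the endpoint pass to one of our fixed charts, with $\Phi(\zeta')$ interior to its set $Q$. This makes $a'_n$ a station for large $n$.

The corresponding path in $\Omega$ has length $O(\rho_n)$, and $|f|\asymp\rho_n$ along it. The number of changes of chart does not depend on $n$. So Proposition \ref{atlas} gives $g'-g=O(\rho_n)$ if $s=1$, and $I'-I=o(\rho_n)$ if $s<1$.

In both cases the statement holds for large $n$, a contradiction.
\end{proof}

A step from $a$ to $a'$ has length at most $1.1\rho$. If it is directed at a point whose distance from $a$ exceeds $10\rho$, it reduces that distance by at least $0.9\rho$. Also $10\rho<|a-x_0|$, because $x_0\notin\Omega$.

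\subsubsection*{The case $s=1$ does not occur}
Start at a station in $B$ and step repeatedly towards $x_0$. We obtain infinitely many stations in $B$, with $\sum\rho_j<\infty$. But $|\log\rho_{j+1}-\log\rho_j|\le M\rho_j$, so $\rho_j$ is bounded away from zero. This is a contradiction.

\subsubsection*{The case $s<1$}
Here $\rho\asymp|g|^{1/(1-s)}=o(|g|)$. Let $r$ be small. We show that the circle $|x-x_0|=r$ lies in $\Omega$.

Start at a station with $|a-x_0|+|g|<r/100$, and take steps with $\vartheta=g/|g|$. Each step increases $|g|$ by at least $0.8\rho$. After finitely many steps, of total length at most $2r$, we have $r\le|g|\le1.01r$. Meanwhile $I$ has changed by at most $2\cdot10^{-3}r$. So $|I-x_0|\le0.012r$, and the station is within $0.03r$ of the circle.

Let $b$ be any point of the circle. Choose points $b_0,\dots,b_N=b$ on it, with $N\le13$, $|b_{j+1}-b_j|\le r/4$, and $b_0$ nearest to the present station. Step towards each $b_j$ in turn, until its distance is at most $10\rho$.

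As long as $10\rho\le r/12$, each leg stays within $r/3$ of the circle and has length at most $r/2$. The total length is then at most $7r$, so $|I-x_0|\le r/20$. Since $g=a-I$, this gives $r/2\le|g|\le2r$, and hence $\rho\asymp r^{1/(1-s)}$. For small $r$, induction on the steps now shows that $10\rho\le r/12$ throughout, and that $\rho$ is bounded below. So every leg ends after finitely many steps.

At the last station $|b-a|\le10\rho$, and Lemma \ref{step} gives $b\in\Omega$. Thus $\Omega$ contains every small circle about $x_0$. This proves Proposition \ref{local}. \qed

\section{Examples}

\subsection{Movable essential singularities}

Both mechanisms that lead to an isolated singularity in the proof appear in elementary equations. The equation
\[
(yy''-y'^2)^2+4yy'^3=0
\]
has the solutions $y=c\exp(1/(x-x_0))$; see \cite{FH}. The local period is $P\sim\pm2\pi i(x-x_0)^2$. So \eqref{period} holds with $s=1/2$, and \eqref{com} reduces to $I=x_0$ at leading order.

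If $\wp$ has the period $2\pi i$, then $y=\wp(\log(x-x_0)+c)$ is single-valued. Eliminating $x_0$ from $(x-x_0)^2y'^2=4y^3-g_2y-g_3$ gives a second order equation for it. The solution is invariant under a contraction about $x_0$, as in Lemma \ref{hopf}.

\subsection{Fixed nonisolated singularities}

Let $y=\exp(\tan(1/x))$. Both $y'/y$ and its derivative are rational in $x$ and $\tan(1/x)$. Hence $y$ solves an equation \eqref{ode} with polynomial coefficients. Its essential singularities accumulate at $0$. So in Theorem \ref{T1} the set $S$ cannot be omitted, and ``countable'' cannot be replaced by ``discrete''.

\subsection{Higher orders}

None of the results extends to order three. The series $\sum x^{n^2}$ satisfies a third order algebraic equation \cite{Jacobi}. It has the unit circle as natural boundary, and it violates both parts of Corollary \ref{C1}. A nonconstant automorphic function for a Schottky group of rank at least two satisfies a third order Schwarzian equation, and its singular set is a Cantor set. The proof uses the order in an essential way: at order two the fibers of $Z$ are curves, so the rescaled solutions satisfy first order equations.

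\begin{Note}
Our results concern branches that are meromorphic on a plane domain. They do not describe the Riemann surface of a solution near points where its branch points accumulate, as in the example of \cite{Smith}. Single-valuedness is used in Lemma \ref{types} to limit the possible curves $C$, and we do not know what replaces that lemma in general.
\end{Note}

\begin{thebibliography}{99}

\bibitem{ABT} M. Abate, F. Bracci and F. Tovena, \emph{Index theorems for holomorphic self-maps}, Ann. of Math. 159 (2004), 819--864.

\bibitem{BM} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem{Chazy} J. Chazy, \emph{Sur les \'equations diff\'erentielles du troisi\`eme ordre et d'ordre sup\'erieur dont l'int\'egrale g\'en\'erale a ses points critiques fixes}, Acta Math. 34 (1911), 317--385.

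\bibitem{Conte} R. Conte, \emph{The Painlev\'e approach to nonlinear ordinary differential equations}, arXiv:solv-int/9710020.

\bibitem{CHF} O. Costin, M. Huang and F. Fauvet, \emph{Global behavior of solutions of nonlinear ODEs: first order equations}, arXiv:1004.0475.

\bibitem{FH} G. Filipuk and R. G. Halburd, \emph{Movable algebraic singularities of second-order ordinary differential equations}, arXiv:0804.2859.

\bibitem{GLS} V. Gromak, I. Laine and S. Shimomura, \emph{Painlev\'e differential equations in the complex plane}, de Gruyter, 2002.

\bibitem{Guillot} A. Guillot, \emph{Meromorphic vector fields with single-valued solutions on complex surfaces}, Adv. Math. 354 (2019), 106742.

\bibitem{GR} A. Guillot and J. Rebelo, \emph{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. 667 (2012), 27--65.

\bibitem{Jacobi} C. G. J. Jacobi, \emph{\"Uber die Differentialgleichung, welcher die Reihen $1\pm2q+2q^4\pm2q^9+$ etc., \dots\ Gen\"uge leisten}, J. Reine Angew. Math. 36 (1848), 97--112.

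\bibitem{KF} T. Kecker and G. Filipuk, \emph{Regularising transformations for complex differential equations with movable algebraic singularities}, arXiv:2101.03432.

\bibitem{MP} M. McQuillan and D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013), 279--319.

\bibitem{Lecons} P. Painlev\'e, \emph{Le\c{c}ons sur la th\'eorie analytique des \'equations diff\'erentielles, profess\'ees \`a Stockholm}, Hermann, Paris, 1897.

\bibitem{RR} J. Rebelo and H. Reis, \emph{On resolution of 1-dimensional foliations on 3-manifolds}, arXiv:1712.10286.

\bibitem{Remmert} R. Remmert, \emph{Classical topics in complex function theory}, Springer, 1998.

\bibitem{Shimomura} S. Shimomura, \emph{A class of differential equations of PI-type with the quasi-Painlev\'e property}, Ann. Mat. Pura Appl. 186 (2007), 267--280.

\bibitem{Smith} R. A. Smith, \emph{On the singularities in the complex plane of the solutions of $y''+y'f(y)+g(y)=P(x)$}, Proc. London Math. Soc. (3) 3 (1953), 498--512.

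\end{thebibliography}
\end{document}
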